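\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\vac}{\mathbf 1}
\newcommand{\Mb}{\overline M}
\newcommand{\bm}{\mathbf m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ep}{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\begin{document}

\begin{center}
{\LARGE\bf Frobenius manifolds of unitary $N=(2,2)$ full vertex algebras and Gromov--Witten theory}
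\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\begin{center}\textbf{\large Abstract}\end{center}

We prove that the topological twist of a unitary $N=(2,2)$ full vertex operator superalgebra with a volume form and convergent operator product expansion is a genus zero cohomological field theory. Its classes are represented by correlation functions, and all integrals over moduli spaces converge without regularization. The cohomology rings thus deform to formal Frobenius manifolds, which are exchanged by the mirror construction. We compute them for Gepner models. The $N=2$ minimal model gives Witten's $r$-spin class in genus zero. For the Fermat Calabi--Yau hypersurface in $\mathbb P^{N-1}$, $N\ge5$, the $B$-twist of the Gepner model gives the period map of the hypersurface, and the $A$-twist gives the analytic continuation of its genus zero Gromov--Witten theory.

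\tableofcontents

\begin{center}\textbf{\large Introduction}\end{center}

Mirror symmetry was discovered as an isomorphism of $N=(2,2)$ superconformal field theories \cite{GP}. Its best known consequence is the count of rational curves on the quintic threefold \cite{CDGP}. The mathematical proofs of this count \cite{Gi,LLY} do not pass through conformal field theory.

Moriwaki \cite{Mo1} formulated these theories as unitary $N=(2,2)$ full vertex operator superalgebras (full VOAs). He defined the mirror algebra $\widehat F$ of such an algebra $F$, and showed that the twisted cohomologies $H(F,d_A)$ and $H(F,d_B)$ are Frobenius algebras when volume forms exist. This explains the mirror relation between Hodge numbers. Witten's prediction \cite{Wi2} that the $A$-twist computes quantum cohomology remains an expectation in \cite[\S4.2]{Mo1}. A single Frobenius algebra is too coarse to test it: for the quintic, the even part of the $A$-ring is $\C[\xi]/(\xi^4)$ whatever the numbers of curves are. The purpose of this paper is to obtain the full genus zero topological theory from $F$, and to prove that for Gepner models it is the predicted geometric theory.

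In physics the higher correlators of chiral primary fields are defined by
\[
\langle a_1,\dots,a_n\rangle_0=\pm\int\prod_{i\ge4}\frac{d^2z_i}{\pi}\,
\Bigl\langle a_1(z_1)a_2(z_2)a_3(z_3)\prod_{i\ge4}\bigl(G^-_{-1/2}\bar G^-_{-1/2}a_i\bigr)(z_i)\Bigr\rangle
\]
\cite{Wi1,DVV}. The integrand is singular wherever points collide. Our first result (Theorem \ref{main}) is that these integrals converge absolutely and are the degrees of classes
\[
\cC_n\colon H(F,d_B)^{\otimes n}\longrightarrow H^*(\Mb_{0,n})
\]
which form a homogeneous \emph{cohomological field theory} of genus zero. In particular they satisfy the WDVV equations. We assume that $F$ has a volume form and that its iterated operator product expansions converge. The second condition holds for every locally $C_1$-cofinite algebra, hence for all rational theories and for all examples in \cite{Mo1}. An algebra of CY type therefore has two Frobenius manifolds, and an isomorphism $\widehat F\cong F'$ identifies the $A$-model of $F$ with the $B$-model of $F'$.

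Our second result determines these structures for \emph{Gepner models}. For the diagonal minimal model of central charge $3-6/r$, the classes $\cC_n$ are Witten's $r$-spin classes (Theorem \ref{spin}). For tensor products of minimal models one obtains Saito's Frobenius manifold of the Fermat singularity (Theorem \ref{saito}). Now let $X\subset\mathbb P^{N-1}$ be the Fermat hypersurface of degree $N\ge5$, and let $F_X$ be its Gepner model. We compute both Frobenius manifolds of $F_X$ on the whole state space and prove (Theorem \ref{geom})
\begin{align*}
B\text{-twist of }F_X\ &=\ \text{period map of the universal deformation of }X,\\
A\text{-twist of }F_X\ &=\ \text{analytic continuation of the quantum cohomology of }X.
\end{align*}
The Gepner model lies far from the large volume limit, so analytic continuation is the form that Witten's prediction takes there \cite{Wi4}.

The first result rests on one observation. The forms defined by correlation functions are not smooth on $\Mb_{0,n}$. However, the twisted Hamiltonian is $b_0^\dagger b_0+b_0b_0^\dagger$, and $b_0$ is the coefficient of the logarithmic differential $dq/q$ at a node. By unitarity, $dq/q$ therefore always comes with a positive power of $|q|$. Forms with this behaviour compute the cohomology of $\Mb_{0,n}$, together with its products and restrictions. For the second result, the WDVV equations reduce everything to one integral over $M_{0,4}$, which we evaluate by spectral flow.

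The construction of closed forms from a topological conformal field theory is standard \cite{Wi1,BCOV,KSV}. Its passage to cohomological field theories is described in \cite{LS} and \cite[\S9.2]{Mn}, where the extension of the forms to the compactification is an assumption. Barannikov and Kontsevich \cite{BK} construct Frobenius manifolds from the Dolbeault complex. The answers we obtain were predicted in physics: see \cite{DVV,Wi3} for minimal models and \cite{Ge,GP,Wi4} for Gepner models. On the geometric side we use the mirror theorem \cite{Gi,LLY}. The relations among $r$-spin classes, primitive forms and Gromov--Witten theory are known from \cite{CR,CIR,HLSW}. What is new here is the derivation of these structures from the correlation functions of a full vertex algebra. We treat only genus zero, and we do not construct the sigma model of a general Calabi--Yau manifold.

Section 1 fixes the setting. Section 2 constructs the cohomological field theory. Section 3 constructs Gepner models and computes their classes, and Section 4 compares them with geometry. Appendix A treats the convergence of operator product expansions, and Appendix B the unitarity of the $SU(2)$ WZW model.

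\bigskip
\begin{center}\textbf{\large Notations}\end{center}
\begin{itemize}
\item[$H$, $\tr$:] the cohomology ring and its trace, \S\ref{s11}
\item[$b_k$, $T$:] the antighost modes and the twisted Hamiltonian, \S\ref{s11}
\item[$m_n$:] the correlation functions, \S\ref{s12}
\item[$\cJ$:] the $J$-function of a Frobenius manifold, \S\ref{s13}
\item[$\Phi_n$, $\cC_n$:] the descent forms and their classes, \S\ref{s21}
\item[$F(W,G)$:] the Gepner model, \S\ref{s31}
\item[$\gamma(s)$:] the function $\Gamma(s)/\Gamma(1-s)$
\end{itemize}

\section{Preliminary}

This section collects the facts on full VOAs and Frobenius manifolds that we need, and states the convergence condition.

\subsection{Unitary $N=(2,2)$ full VOA}\label{s11}

We use the definitions of \cite[\S1]{Mo1}. Let $F$ be a unitary $N=(2,2)$ full VOA of central charge $(3d,3d)$, where $d>0$ is real. It has a Hermitian form $\langle\ ,\ \rangle$ and an anti-linear involution $\phi$. Set
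\[
Q=d_B=G^+_{-1/2}+\bar G^+_{-1/2},\qquad b_k=G^-_{k+1/2},\qquad T=L_0-\tfrac12J_0,
\]
and define $\bar b_k,\bar T$ likewise. The $N=2$ relations and $(G_s^+)^\dagger=G^-_{-s}$ give
\begin{equation}\label{rel}
[b_k,b_l]_+=0,\quad [Q,b_{-1}]_+=L_{-1},\quad [T,b_k]=-kb_k,\quad T=b_0^\dagger b_0+b_0b_0^\dagger,
\end{equation}
and the barred analogues. Since $(-1)^F=e^{\pi i(J_0-\bar J_0)}$, the eigenvalues of $T-\bar T$ are integers. The following is proved in \cite[\S2]{Mo1}.

\begin{enumerate}
\item The space $H=\ker T\cap\ker\bar T$ of c-c primary vectors is killed by $Q$ and by $b_k,\bar b_k$ for $k\ge0$. With the product $aa'=a(-1,-1)a'$ it is isomorphic to the ring $H(F,d_B)$. It is the sum of the eigenspaces $H^{p,\bar p}$ of $(J_0,\bar J_0)$, where $0\le p,\bar p\le d$.
\item A \emph{volume form} is a nonzero $\ep\in H^{d,d}$. It is killed by $G^+_s,\bar G^+_s$ for $s\ge-3/2$, and satisfies $L_{-1}\ep=J_{-1}\ep$ and $\bar L_{-1}\ep=\bar J_{-1}\ep$. If it exists, then $H^{d,d}=\C\ep$. Moreover, with $\tr=\langle\ep,-\rangle/\|\ep\|^2$, the pairing $\eta(a,a')=\tr(aa')$ on $H$ is non-degenerate.
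\end{enumerate}
Taking adjoints, we get
\begin{equation}\label{trace}
\tr\circ\,Q=0,\qquad \tr\circ\,b_k=\tr\circ\,\bar b_k=0\qquad(k=-1,0,1).
\end{equation}

The mirror algebra $\widehat F$ is obtained by $\bar J\mapsto-\bar J$ and $\bar\tau^\pm\mapsto\bar\tau^\mp$. We say that $F$ is of \emph{CY type} if $H^{d,d}$ and $H^{d,0}$ are nonzero. Then $\widehat F$ is also of CY type, and $H(F,d_A)=H(\widehat F,d_B)$ \cite[\S4.2]{Mo1}.

\subsection{Convergent operator product expansion}\label{s12}

Let $X_n\subset\C^n$ be the space of distinct points, and let $\overline F=\prod F_{h,\bar h}$. \emph{Correlation functions} of $F$ are graded symmetric multilinear maps
\[
m_n(a_1,\dots,a_n;z)\in\overline F\qquad(a_i\in F,\ z\in X_n)
\]
with real analytic matrix elements, such that $Y(a_1,z_1)\cdots Y(a_n,z_n)\vac$ converges absolutely and locally uniformly to $m_n$ on $|z_1|>\dots>|z_n|$. They are unique if they exist. The usual covariance and Ward identities hold on this domain, and hence on $X_n$ by analyticity.

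A \emph{tree} on $[n]=\{1,\dots,n\}$ is a set $\cT$ of proper subsets $S\subset[n]$ with $|S|\ge2$, any two of which are nested or disjoint. Its vertices are the sets $S\in\cT$ and the root $[n]$. The \emph{children} of a vertex are its maximal proper subsets among the elements of $\cT$ and the singletons. We order them in any way.

Let $U_\cT$ be the connected manifold of tuples $u=(u^S)$, where $u^S$ is a configuration of the children of the vertex $S$ with the last child at $0$. For $q\in(\C^\times)^{\cT}$ put
\begin{equation}\label{coord}
\lambda_S=\prod_{S\subset S'\in\cT}q_{S'},\qquad z_i(q,u)=\sum_{S\ni i}\lambda_Su^S_i .
\end{equation}
Here the sum is over vertices, and $u^S_i$ is the position of the child of $S$ containing $i$. Define $m_{\{i\}}=a_i$, and recursively $m_S=m(\dots,m_C,\dots;\lambda_Su^S)$, where $C$ runs over the children of $S$ and each $m_C$ is expanded into homogeneous components. We call $m_{[n]}$ the \emph{$\cT$-series}. By scale covariance, each of its terms is a monomial in $q,\bar q$ with real exponents, times a real analytic function of $u$.

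\begin{dfn}\label{ope}
We say that $F$ has \textbf{convergent OPE} if it has correlation functions and the following holds. For every matrix element of a $\cT$-series and every compact $K\subset U_\cT$, the series converges normally in $u\in K$ for all small nonzero $q_S$, and its sum is the matrix element of $m_n(a_1,\dots,a_n;z(q,u))$.
\end{dfn}

This is a nested form of the convergence axiom for full field algebras in \cite{HK}. It is preserved by tensor products.

Following \cite{AMT,Mo3}, call $F$ \emph{locally $C_1$-cofinite} if it is a direct sum $\bigoplus_iM_i\otimes\overline{M_i'}$, where $M_i,M_i'$ are $C_1$-cofinite modules over a holomorphic and an anti-holomorphic sub-VOA, each summand has a definite parity, and on each pair of summands $Y$ is a finite sum of tensor products of intertwining operators. This holds for lattice theories. It also holds for conformal extensions of $V\otimes\overline{V'}$ with $V,V'$ strongly rational \cite[Theorem 2.10]{ADL}. We prove the following in Appendix A.

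\begin{prop}\label{cof}
A locally $C_1$-cofinite full vertex operator superalgebra has convergent OPE.
\end{prop}

\subsection{Cohomological field theory and Frobenius manifold}\label{s13}

Let $(H,\tr)$ be a Frobenius superalgebra with pairing $\eta$. For $S\subset[n]$ with $2\le|S|\le n-2$, let $D_S\cong\Mb_{0,n-|S|+1}\times\Mb_{0,|S|+1}$ be the corresponding boundary divisor of $\Mb_{0,n}$.

\begin{dfn}\label{cohft}
A \textbf{genus zero cohomological field theory} on $H$ is a family of even $S_n$-equivariant maps $\cC_n\colon H^{\otimes n}\to H^*(\Mb_{0,n})$, $n\ge3$, such that:
\begin{enumerate}
\item $\cC_3(a_1,a_2,a_3)=\tr(a_1a_2a_3)$;
\item $\cC_{n+1}(a,\vac)=\pi^*\cC_n(a)$, where $\pi$ forgets the last point;
\item $\cC(a,a')|_{D_S}=\cC(a,\mu(a'))$, where $a'$ denotes the inputs in $S$, and $\mu(a')\in H^*(\Mb_{0,|S|+1})\otimes H$ is defined by $\eta(e,\mu(a'))=\cC(e,a')$ for $e\in H$.
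\end{enumerate}
\end{dfn}

Write $\langle a_1,\dots,a_n\rangle_0=\int\cC_n(a_1,\dots,a_n)$. By \cite{KM}, the potential $\mathcal F(t)=\sum_n\langle t,\dots,t\rangle_0/n!$ satisfies the WDVV equations and determines the classes $\cC_n$. It makes $H$ a formal Frobenius manifold, with product $\eta(a\circ_ta',a'')=\partial_a\partial_{a'}\partial_{a''}\mathcal F$. There is a unique $\mathcal S(t,z)\in\operatorname{End}(H)[z^{-1}][[t]]$ with
\begin{equation}\label{fund}
z\,\partial_a\mathcal S=\mathcal S\cdot(a\circ_t),\qquad \mathcal S(0,z)=\mathrm{id}.
\end{equation}
The \emph{$J$-function} is $\cJ=\mathcal S\vac=\vac+z^{-1}t+z^{-2}\nabla\mathcal F+\cdots$.

The next lemma is the reconstruction argument of Kontsevich and Manin.

\begin{lem}\label{recon}
Suppose that $H$ is even and generated by $x_1,\dots,x_N$. Then $\mathcal F$ is determined by the correlators $\langle a,a',x_{i_1},\dots,x_{i_m}\rangle_0$.
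\end{lem}

\begin{proof}
Let $x$ be a generator and $I$ a list of inputs. Modulo products of correlators with fewer inputs, WDVV gives
\[
\langle xa,a',a'',I\rangle_0\equiv\langle a,xa',a'',I\rangle_0+\langle x,a',aa'',I\rangle_0-\langle x,a,a'a'',I\rangle_0 .
\]
Take monomials as inputs, and apply this when none of $xa,a',a''$ is a generator or the unit. The first term on the right has a shorter first entry. The other two have fewer inputs that are not generators. We conclude by induction on the number of inputs, then on the number of non-generators, then on the length of the first entry.
\end{proof}

\section{Cohomological field theory of unitary $N=(2,2)$ full VOA}

In this section $F$ has convergent OPE and a volume form $\ep$. We define the descent forms and state the main theorem in \S\ref{s21}. Section \ref{s22} introduces a complex of singular forms, and \S\ref{s23} shows that the descent forms belong to it.

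\subsection{Descent forms}\label{s21}

We extend $m_n$ to inputs with coefficients in differential forms, treating one-forms as odd and using the Koszul sign rule. Put $E(z)=\exp(dz\,b_{-1}+d\bar z\,\bar b_{-1})$ and
\[
\bm(a_1,\dots,a_n;z)=m_n\bigl(E(z_1)a_1,\dots,E(z_n)a_n;z\bigr).
\]
For $a_i\in H$, the \emph{descent form} on $X_n$ is $\Phi_n(a_1,\dots,a_n)=\tr\bm(a_1,\dots,a_n;z)$.

\begin{lem}\label{basic}
For $n\ge3$, $\Phi_n$ is the pull-back of a closed form on $M_{0,n}$, which we denote by the same letter. Moreover $\Phi_2(a_1,a_2)=\tr(a_1a_2)$ and $\Phi_3(a_1,a_2,a_3)=\tr(a_1a_2a_3)$.
\end{lem}

\begin{proof}
By \eqref{rel}, $QE(z)=E(z)(Q-dz\,L_{-1}-d\bar z\,\bar L_{-1})$. The operator $Q$ is a derivation, $Qa_i=0$, and $\partial_{z_i}$ acts on $m_n$ as $L_{-1}$ in the $i$-th input. Hence $(d+Q)\bm=0$, and $d\Phi_n=0$ by \eqref{trace}.

For $k=-1,0,1$ the Ward identity is
\begin{equation}\label{ward}
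b_k\,m_n(a;z)=\sum_i\pm\, m_n\Bigl(\dots,\sum_{j=-1}^k\tbinom{k+1}{j+1}z_i^{k-j}b_ja_i,\dots;z\Bigr).
\end{equation}
For $j\ge0$, $b_j$ commutes with $E(z_i)$ and kills $H$. So $b_k\bm$ is the contraction of $\bm$ with the vector field $\sum_iz_i^{k+1}\partial_{z_i}$. By \eqref{trace}, $\Phi_n$ is annihilated by contraction with these vector fields, and likewise with their conjugates. They span the tangent spaces of the connected fibres of $X_n\to M_{0,n}$, so $\Phi_n$ descends.

For $n=2,3$ they span the whole tangent space. Then $\Phi_n$ is a constant function, equal to the constant term of its radial expansion.
\end{proof}

\begin{thm}\label{main}
Let $F$ be a unitary $N=(2,2)$ full VOA of central charge $(3d,3d)$ with convergent OPE and a volume form. Then each $\Phi_n$ has a cohomology class $[\Phi_n]\in H^*(\Mb_{0,n})$. Let $\cC_n$ be obtained from it by multiplying the part of degree $2k$ by $(2\pi i)^{-k}$.
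\begin{enumerate}
\item The maps $\cC_n$ form a genus zero cohomological field theory on the Frobenius algebra $H(F,d_B)$.
\item For $a_i\in H^{p_i,\bar p_i}$, the class $\cC_n(a_1,\dots,a_n)$ vanishes unless $\sum p_i=\sum\bar p_i=d+k$ for an integer $k\ge0$. In that case it lies in $H^{2k}(\Mb_{0,n})$.
\item We have $\langle a_1,\dots,a_n\rangle_0=(2\pi i)^{3-n}\int_{M_{0,n}}\Phi_n(a_1,\dots,a_n)$, and the integral converges absolutely.
\item The classes of a tensor product are the cup products of the classes of the factors.
\end{enumerate}
\end{thm}

Fixing $z_1,z_2,z_3$ in (3) gives the formula in the Introduction. Since the construction uses only the structure of $F$, we obtain:

\begin{cor}
If $F$ is of CY type with convergent OPE, then $H(F,d_A)$ and $H(F,d_B)$ are formal Frobenius manifolds. An isomorphism $\widehat F\cong F'$ identifies the Frobenius manifolds $H(F,d_A)$ and $H(F',d_B)$, up to the normalization of the trace.
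\end{cor}

\subsection{Tame forms}\label{s22}

Let $\Mb$ be a compact complex manifold, $D$ a simple normal crossing divisor, and $M=\Mb\setminus D$. In a chart $(q_1,\dots,q_m,w)$ with $D=\{q_1\cdots q_m=0\}$, expand a form on $M$ in the frame $dq_i/q_i,\ d\bar q_i/\bar q_i,\ dw,\ d\bar w$.

Call the form \emph{admissible} if, near every point of $\Mb$ and for some $\delta>0$, each coefficient extends continuously and is $O(\prod|q_i|^\delta)$. Here the product runs over those $i$ for which $dq_i/q_i$ or $d\bar q_i/\bar q_i$ occurs in the term. Equivalently, the form lies locally in the algebra generated by the continuous forms on $\Mb$ and by
\begin{equation}\label{gens}
|q_i|^\delta\,dq_i/q_i,\qquad |q_i|^\delta\,d\bar q_i/\bar q_i\qquad(\delta>0).
\end{equation}
Call a form \emph{tame} if it and its distributional exterior derivative on $M$ are admissible.

\begin{lem}\label{tame}
Tame forms make up a differential graded algebra, and the inclusion of the smooth forms on $\Mb$ induces an isomorphism on cohomology. The following operations are defined on tame forms and induce the usual operations on cohomology:
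\begin{enumerate}
\item pull-back by a holomorphic map $\Mb'\to\Mb$ that sends $M'$ into $M$;
\item restriction to a component $\{q_1=0\}$ of $D$, defined as the limit of the restrictions to the slices $q_1=\mathrm{const}$;
\item the absolutely convergent integral over $M$.
\end{enumerate}
\end{lem}

\begin{proof}
For continuous forms with continuous derivative, the Leibniz rule, Cartan's formula and the naturality of $d$ follow by mollification. Under a map as in (1), each $q_i$ pulls back to a unit times a monomial, so the forms \eqref{gens} pull back to admissible forms. This proves that (1) is defined and that admissibility does not depend on the chart. The limit in (2) restricts the continuous forms and kills the generators \eqref{gens} with $i=1$. It is therefore independent of the chart. It commutes with $d$ because it is locally uniform.

Tame forms give a complex of fine sheaves on $\Mb$. To see that it resolves $\C$, centre a chart at a point. Let $\rho_s(q,w)=(sq,sw)$, and let $v$ be the vector field generating this scaling. Put
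\[
K\alpha=\int_0^1\rho_s^*(\iota_v\alpha)\,\frac{ds}{s}.
\]
Take $\delta\le1$. Contraction with $dw$ produces a factor $sw$. Contraction with $dq_i/q_i$ occurs only in terms whose coefficient has a factor $O(|sq_i|^\delta)$. So the integrand satisfies the admissibility bounds with an extra factor $s^\delta$, and $K\alpha$ is admissible. As $s\to0$, $\rho_s^*\alpha$ tends to the value $\alpha(0)$ of the part of degree zero. Thus $dK\alpha+Kd\alpha=\alpha-\alpha(0)$, which proves the Poincar\'e lemma.

It follows that every closed tame form is a smooth closed form plus an exact tame form. This gives the statements on products, (1) and (2).

An admissible form of top degree is bounded by $\prod_i|q_i|^{\delta-2}$ times the Euclidean volume, so it is integrable. It remains to show that $\int_Md\alpha=0$ for tame $\alpha$. We may assume that $\alpha$ is supported in a chart. Let $\chi_R=\prod_i\chi(R^{-1}\log|q_i|)$, where $\chi$ is smooth, vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. A term of $\alpha$ that contributes to $d\chi_R\wedge\alpha$ contains a logarithmic differential for every $i$. Hence $\int\chi_R\,d\alpha=-\int d\chi_R\wedge\alpha=O(1/R)$.
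\end{proof}

\subsection{Behaviour at the boundary}\label{s23}

Let $P\colon\overline F\to H$ be the orthogonal projection.

\begin{prop}\label{bdry}
The form $\Phi_n$ is tame on $\Mb_{0,n}$. Let $a'$ be the inputs in $S$ and let $u$ be a configuration of $S$ with its last point at $0$. Then
\begin{align}
\Phi(a,a')|_{D_S}&=\Phi\bigl(a,P\bm(a';u)\bigr),\label{split}\\
\eta\bigl(e,P\bm(a';u)\bigr)&=\Phi(e,a')\big|_{(\infty,u)}\qquad(e\in H).\label{infty}
\end{align}
\end{prop}

\begin{proof}
For $q\in\C^\times$ put
\[
D(q)=q^T\bar q^{\bar T}\exp\Bigl(\frac{dq}{q}b_0+\frac{d\bar q}{\bar q}\bar b_0\Bigr).
\]
This is single-valued because $T-\bar T$ is integral. It satisfies $D(q)D(q')=D(qq')$ and is the identity on $H$. For arbitrary $a_j\in F$ we have
\begin{equation}\label{cov}
E(w)D(q)\,\bm(\dots,a_j,\dots;u)=m\bigl(\dots,E(w+qu_j)D(q)a_j,\dots;qu\bigr).
\end{equation}
Indeed, by \eqref{ward}, $b_{-1}$ acts on the $j$-th input as $b_{-1}$, and $b_0$ acts as $b_0+u_jb_{-1}$. The operator $q^T\bar q^{\bar T}$ acts on each input and replaces $u$ by $qu$. Finally $q^Tb_{-1}q^{-T}=qb_{-1}$, and $dw+q(du_j+u_j\,dq/q)=d(w+qu_j)$.

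Let $\cT$ be a tree and $a_i\in H$. Define $\bm_{\{i\}}=a_i$ and
\[
\bm_S=\bm(\dots,D(q_C)\bm_C,\dots;u^S),
\]
omitting $D$ when the child $C$ is a singleton. Apply \eqref{cov} at each vertex, starting from the root. This shows that $\bm_{[n]}$ is, as a formal series, the $\cT$-series with inputs $E(z_i(q,u))a_i$.

The latter is a finite sum of $\cT$-series with constant inputs, multiplied by forms that are polynomial in $q,\bar q,u,\bar u$. Definition \ref{ope} therefore gives a normally convergent expansion
\begin{equation}\label{exp}
\Phi_n=\tr\bm_{[n]}=\sum_{h,\bar h}\Phi_{h,\bar h}\prod_{S\in\cT}q_S^{h_S}\bar q_S^{\bar h_S}.
\end{equation}
Here $(h_S,\bar h_S)$ is the eigenvalue of $(T,\bar T)$ on the component of $\bm_S$ that is inserted. The coefficient $\Phi_{h,\bar h}$ is a polynomial in $dq_S/q_S$ and $d\bar q_S/\bar q_S$, whose coefficients are forms in $u$.

Now we use unitarity. By \eqref{rel}, $h_S,\bar h_S\ge0$. If $h_S=\bar h_S=0$, then $b_0$ and $\bar b_0$ kill the inserted component, so $\Phi_{h,\bar h}$ contains neither $dq_S/q_S$ nor $d\bar q_S/\bar q_S$. Only finitely many charges occur in $\bm_S$, and the spectrum of $L_0+\bar L_0$ is discrete. So there is $\delta>0$ with $h_S+\bar h_S\ge\delta$ in all other terms. Hence \eqref{exp} is admissible along $\{\prod q_S=0\}$.

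Every point of $\Mb_{0,n}$ has a chart of this kind. Choose a component of the stable curve as the root, and let $\cT$ consist of the sets of marked points beyond its nodes and beyond all further nodes. Fix the positions of three children of the root and of two children of each other vertex. The remaining $u$ and the $q_S$ in \eqref{coord} are then local coordinates, with $D_S=\{q_S=0\}$. Thus $\Phi_n$ is admissible, and it is tame because it is closed.

For $\cT=\{S\}$, the limit $q_S\to0$ of \eqref{exp} is the term $h_S=\bar h_S=0$. This is \eqref{split}. Apply the same limit to the inputs $(e,a')$, with $e$ at a fixed point $z_0\neq0$. The configuration $(z_0,qu)$ tends to $(\infty,u)$ in $M_{0,|S|+1}$, and $\Phi_2=\eta$. This gives \eqref{infty}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The class $[\Phi_n]$ and statement (3) come from Proposition \ref{bdry} and Lemma \ref{tame}.

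Since $b_{-1}$ lowers $J_0$ by one, $\Phi_n(a_1,\dots,a_n)$ has pure type $(\sum p_i-d,\ \sum\bar p_i-d)$. The cohomology of $\Mb_{0,n}$ is spanned by closed forms of types $(j,j)$ \cite{Ke}. Pairing with them gives (2). In particular $\cC_n$ is even.

Equivariance follows from the symmetry of $m_n$. Axiom (1) of Definition \ref{cohft} is Lemma \ref{basic}. Since $E(z)\vac=\vac$, we have $\Phi_{n+1}(a,\vac)=\pi^*\Phi_n(a)$, which gives axiom (2). Axiom (3) follows from \eqref{split} and \eqref{infty}. The rescaling by powers of $2\pi i$ commutes with products and pull-backs. This proves (1).

For a tensor product, $m_n$, $E(z)$ and $\tr$ factorize. So $\Phi_n$ is the wedge product of the forms of the factors, and (4) follows from Lemma \ref{tame}.
\end{proof}

\section{Minimal models and Gepner models}

We first realize Gepner models as unitary full VOAs, in a form that makes their correlation functions comparable with those of minimal models. We then compute the classes $\cC_n$.

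\subsection{Construction}\label{s31}

Let $r\ge3$ and $k=r-2$. Let $\mathsf L_0,\dots,\mathsf L_k$ be the integrable modules of level $k$ for $\widehat{\mathfrak{sl}}_2$, with currents $\mathsf e,\mathsf h,\mathsf f$. The WZW model $\mathcal W_r=\bigoplus_l\mathsf L_l\otimes\overline{\mathsf L}_l$ is a full VOA with a non-degenerate invariant form \cite{HK}. The following is proved in Appendix B.

\begin{prop}\label{wzw}
The algebra $\mathcal W_r$ is unitary, with $\phi(\mathsf e)=-\mathsf f$ and $\phi(\mathsf h)=-\mathsf h$ on both sides. It has highest weight vectors $v_l\in\mathsf L_l\otimes\overline{\mathsf L}_l$ such that $v_0=\vac$, $v_{l+1}$ is the leading coefficient of $Y(v_1,z)v_l$ for $l<k$, and
\begin{equation}\label{norm}
\|v_l\|^2=\gamma\bigl(\tfrac{l+1}{r}\bigr)\big/\gamma\bigl(\tfrac1r\bigr).
\end{equation}
\end{prop}

Let $V_\Z$ be the complex free fermion, with fields $\psi^\pm$ and current $\mathsf j$. In the unitary algebra $\mathcal A_r=\mathcal W_r\otimes V_\Z\otimes\overline{V}_\Z$ put
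\[
K=\mathsf h-2\mathsf j,\qquad J=\mathsf j+K/r,\qquad \tau^+=r^{-1/2}\,\mathsf e\otimes\psi^+,\qquad\tau^-=\phi(\tau^+).
\]
Define $\bar K,\bar J,\bar\tau^+$ in the same way, and let $\bar\tau^-=-\phi(\bar\tau^+)$. The current $K$ has level $2r$.

We recall the coset construction \cite{DPYZ,Ad}. The fields $J,\tau^\pm$ generate the commutant of $K$, which is the $N=2$ algebra of central charge $3k/r$. We have
\[
\mathsf L_l\otimes V_\Z=\bigoplus_{m\equiv l\ (2)}\cM_{l,m}\otimes\pi_m,
\]
where $\pi_m$ is the Fock module with $K_0=m$ and $\cM_{l,m}$ is an irreducible unitary $N=2$ module. There are isomorphisms $\cM_{l,m}\cong\cM_{k-l,m+r}$. For $|m|\le l$ the highest weight is $(L_0,J_0)=\bigl(\frac{l(l+2)-m^2}{4r},\frac mr\bigr)$. Consequently:
\begin{itemize}
\item[(K1)] $\cM_{l,m}$ contains a vector with $T=0$ exactly when $m\equiv l$ or $m\equiv-l-2$ modulo $2r$. This vector is unique up to scalars, and its charge is $l/r$ or $(k-l)/r$, respectively.
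\item[(K2)] $\cM_{l,m}$ contains a vector of weight $0$ exactly when $(l,m)=(0,0)$ or $(k,r)$, with $m$ taken modulo $2r$.
\end{itemize}

Now let $W=x_1^{r_1}+\dots+x_N^{r_N}$ with all $r_i\ge3$. On $\Z^N$ put
\[
\nu\cdot g=\sum_i\nu_ig_i/r_i,\qquad R=\bigoplus_ir_i\Z,\qquad\varrho=(1,\dots,1).
\]
Let $G$ be a group with $R\subset G\subset\Z^N$, so that $G/R$ is a group of diagonal symmetries of $W$. Let $G^T=\{\nu\in\Z^N\mid\nu\cdot G\subset\Z\}$. We assume $\varrho\in G^T$, which means that $G/R\subset SL_N$.

Let $\Omega\subset\bigotimes_i\mathcal A_{r_i}$ be the space of highest weight vectors for all $K_i,\bar K_i$. Write $\Omega^{(\nu,g)}$, for $\nu,g\in\Z^N$, for the subspace where their zero modes are $\nu_i+g_i$ and $\nu_i-g_i$. By \cite[Theorem 5.3]{Mo2} and \cite[\S3.1 and Appendix A]{Mo1}, removing the Heisenberg factors from $Y$ gives a vertex operator $\hat Y$ which makes $\Omega$ a unitary generalized full VOA. Its monodromy is governed by the form
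\[
(\alpha,\alpha')=\nu\cdot g'+\nu'\cdot g,\qquad\alpha=(\nu,g),\ \alpha'=(\nu',g').
\]
This form is even on $\Lambda=G^T\oplus G$. Put $\Lambda_0=R\oplus R$ and
\[
B=\bigoplus_{\alpha\in\Lambda}\Omega^\alpha,\qquad
Y_B(a,z)a'=(-1)^{g\cdot\nu'}\,\hat Y(a,z)a'\quad(a\in\Omega^\alpha,\ a'\in\Omega^{\alpha'}).
\]

\begin{prop}\label{gepner}
The algebra $B$ has a quotient $F(W,G)\cong\bigoplus_{\alpha\in\Lambda/\Lambda_0}\Omega^\alpha$ which is a unitary $N=(2,2)$ full VOA with convergent OPE and $d=\sum(1-2/r_i)$. It has the following properties.
\begin{enumerate}
\item $F(W,R)=\bigotimes_iM_{r_i}$, where $M_r=F(x^r,r\Z)$ is the diagonal minimal model.
\item The subalgebra $\{g\in R\}$ of $F(W,G)$ is the subalgebra $\{\nu\in G^T\}$ of $F(W,R)$.
\item If also $\varrho\in G$, then the mirror algebra of $F(W,G)$ is isomorphic to $F(W,G^T)$.
\end{enumerate}
\end{prop}

\begin{proof}
The sign $(-1)^{g\cdot\nu'}$ is bimultiplicative. Its commutator is $(-1)^{(\alpha,\alpha')}$, and its value on the diagonal is $(-1)^{(\alpha,\alpha)/2}$. These are exactly the signs by which locality and invariance for $\hat Y$ differ from those for a full VOA. So $B$, with the restricted form and involution, satisfies the axioms of a unitary full VOA, except that its weight spaces are infinite-dimensional.

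By (K2), $B_{0,0}$ is the sum of one line in $\Omega^\lambda$ for each $\lambda\in\Lambda_0$. By unitarity its elements are killed by $L_{-1}$ and $\bar L_{-1}$. So $B_{0,0}$ is a commutative algebra over which $Y_B$ is bilinear. A unit vector $e$ in one of the lines satisfies $\phi(e)e=\vac$ and acts unitarily on $B$. Choosing unit vectors for the standard basis of $\Lambda_0$ identifies $B_{0,0}$ with the group algebra $\bigoplus\C e_\lambda$, where $\phi(e_\lambda)=e_{-\lambda}$. Define
\[
F(W,G)=B\Big/\sum_\lambda(e_\lambda-\vac)B .
\]
The involution $\phi$ descends, and so does the invariant form $\sum_\lambda(e_\lambda a,a')$. On a set of representatives $\Omega^\alpha$ the Hermitian form is the original one, so it is positive. Another choice of unit vectors differs by a unitary character of $\Lambda_0$. This character extends to $\Lambda$, so the quotient is the same up to isomorphism.

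The sums of the currents $J_i,\tau_i^\pm$ and of their barred versions lie in $\Omega^0$. They give the $N=(2,2)$ structure. On $\Omega^{(\nu,g)}$, the operator $J_0-\bar J_0$ is the total fermion charge plus the even integer $2\varrho\cdot g$. Hence $e^{\pi i(J_0-\bar J_0)}=(-1)^F$.

Each $\cM_{0,0}$ contains, as a conformal subalgebra, the tensor product of a parafermion VOA and a lattice VOA. This is strongly rational \cite{ALY}. So $F(W,G)$ has convergent OPE by Proposition \ref{cof}.

For (1) and (2), choose representatives with $g=0$, on which the sign is trivial.

For (3), apply in each factor the Weyl reflection to the right-moving currents, and the reflection $\bar{\mathsf j}\mapsto-\bar{\mathsf j}$ to the right-moving fermions. This unitary automorphism fixes the left-moving currents and negates $\bar K_i$ and $\bar J_i$. After composing it with a suitable $\exp(i\sum\theta_i\bar J_{i,0})$, it exchanges $\bar\tau_i^+$ and $\bar\tau_i^-$. It preserves $\hat Y$ and sends $\Omega^{(\nu,g)}$ to $\Omega^{(g,\nu)}$. The signs $(-1)^{g\cdot\nu'}$ and $(-1)^{\nu\cdot g'}$ differ by the coboundary of $(-1)^{\nu\cdot g}$. Multiplying by this function gives the required isomorphism.
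\end{proof}

Apply (K1) to both sides of each factor $\bigoplus_l\cM_{l,\nu_i+g_i}\otimes\overline{\cM}_{l,\nu_i-g_i}$. This gives the following description of the cohomology.

\begin{lem}\label{states}
The space $H(F(W,G),d_B)$ has one basis vector for each $(\nu,g)\in\Lambda$ with $0\le\nu_i,g_i<r_i$ such that, for every $i$, one of the following holds:
\begin{enumerate}
\item $g_i=0$ and $\nu_i\le r_i-2$; the $i$-th factor then has charge $(\nu_i,\nu_i)/r_i$;
\item $g_i\ne0$ and $\nu_i=r_i-1$; the $i$-th factor then has charge $(g_i-1,r_i-1-g_i)/r_i$.
\end{enumerate}
\end{lem}

In $M_r$ put $x=v_1$. By Proposition \ref{wzw}, $x^l=v_l$ for $l\le k$, so $H(M_r,d_B)=\C[x]/(x^{r-1})$. In general, the \emph{untwisted sector} $\{g=0\}$ is therefore
\[
H_0=\operatorname{span}\{x^\nu\mid\nu\in G^T,\ 0\le\nu_i\le r_i-2\}=\Jac(W)^G .
\]
It contains the volume form $\ep=\prod x_i^{r_i-2}$, which we use to normalize $\tr$. If $\varrho\in G$, then $(\nu,g)\equiv(-\varrho,-\varrho)$ gives a vector in $H^{d,0}$, so $F(W,G)$ is of CY type.

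\subsection{Minimal models and Witten's class}

Witten's $r$-spin classes $W^r_{0,n}(l_1,\dots,l_n)$, $0\le l_i\le r-2$, form a genus zero cohomological field theory on $\C[x]/(x^{r-1})$. Their complex degree is $(\sum l_i-r+2)/r$, and $\int W^r_{0,4}(1,1,r-2,r-2)=1/r$ \cite{Wi3,PPZ}.

\begin{thm}\label{spin}
After multiplying $x$ by a complex number of modulus one, the classes of $M_r$ are
\[
\cC_n(x^{l_1},\dots,x^{l_n})=W^r_{0,n}(l_1,\dots,l_n).
\]
\end{thm}

\begin{proof}
By homogeneity, $\langle x^l,x^{l'},x,\dots,x\rangle_0$ with $m\ge2$ further inputs $x$ vanishes unless $l+l'=m(r-1)-2$. This forces $m=2$ and $l=l'=r-2$. By Lemma \ref{recon}, both theories are therefore determined by the number $\langle x,x,\ep,\ep\rangle_0$, where $\ep=x^{r-2}$. Replacing $x$ by $\zeta x$ multiplies this number by $\zeta^r$. So it suffices to show that its modulus is $1/r$.

Let $y=b_{-1}\bar b_{-1}x$. The $N=2$ relations show that $y$ is quasi-primary, that it is a highest weight vector for $J,\bar J$, and that $\|y\|=\|x\|/r$. Its weight is $\frac1{2r}+\frac12$ and its charge is $\frac1r-1$, on both sides.

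Put one $\ep$ at infinity. By \eqref{infty}, the top degree part of $\Phi_4$ is $\pm f(z)\,dz\wedge d\bar z$, where $f(z)$ is the coefficient of $\vac$ in $m_3(x,y,\ep;1,z,0)$. This is a three-point function of quasi-primary vectors. Hence
\[
f(z)=C\,|z|^{2/r-2}\,|1-z|^{-4/r}.
\]
Here $C$ is the coefficient of $\vac$ in $Y(x,1)y'$, and $y'$ is the component of $Y(y,1)\ep$ of weight $(\frac1{2r},\frac1{2r})$. The vector $\phi(y')$ lies in $H^{1/r,1/r}=\C x$. So $|C|=\|x\|\,\|y'\|$.

To find $\|y'\|$, consider the generalized full VOA of highest weight vectors for $J,\bar J$ in $M_r$. By \S\ref{s11}(2), the vertex operators of $\ep$ and $\phi(\ep)$ in it are constant, and $y'=\pm\ep\cdot y$ \cite[\S3.2]{Mo1}. Invariance of the form and associativity give
\[
\|y'\|^2=\bigl|\langle y,(\phi(\ep)\cdot\ep)\cdot y\rangle\bigr|=\|\ep\|^2\|y\|^2 .
\]
By \eqref{norm}, $\|x\|^2=\gamma(2/r)/\gamma(1/r)$ and $\|\ep\|=1/\gamma(1/r)$. Thus $|C|=\gamma(2/r)/(r\,\gamma(1/r)^2)$.

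The complex beta integral is
\[
\frac1\pi\int_\C|z|^{2s-2}|1-z|^{2s'-2}\,d^2z=\gamma(s)\gamma(s')\gamma(1-s-s').
\]
With $s=1/r$ and $s'=1-2/r$ we obtain
\[
|\langle x,x,\ep,\ep\rangle_0|=\frac{\gamma(2/r)}{r\,\gamma(1/r)^2}\;\gamma(1/r)^2\,\gamma(1-2/r)=\frac1r .\qedhere
\]
\end{proof}

We fix these phases from now on. By Theorem \ref{main}(4) and Proposition \ref{gepner}, the classes of $F(W,G)$ on the untwisted sector are
\begin{equation}\label{prod}
\cC_n(x^{\nu^1},\dots,x^{\nu^n})=\prod_{i=1}^NW^{r_i}_{0,n}(\nu^1_i,\dots,\nu^n_i).
\end{equation}

\begin{rem}
The normalization that produces $1/r$ is the one in which $\|x^\nu\|^2=\prod_i\gamma(\frac{\nu_i+1}{r_i})/\gamma(\frac1{r_i})$. These numbers agree with the $tt^*$ metric of the Fermat potential found in \cite{CV}. We do not use this.
\end{rem}

\subsection{Primitive forms}

We recall Saito's Frobenius manifold for $-W$, in the description of \cite{LLS} and \cite[\S3]{LLSS}. For $p\in\C[x]((z))$, let $[p]$ be its class modulo the elements $z\,\partial_ip'-p'\,\partial_iW$. The quotient is $\Jac(W)((z))$, with the monomial basis, and the reduction rules are
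\begin{equation}\label{red}
[x_i^{r_i}x^\nu]=z\,\frac{\nu_i+1}{r_i}\,[x^\nu],\qquad [x^\nu]=0\ \text{ if some }\nu_i=r_i-1 .
\end{equation}
The monomial basis is a good basis \cite{HLSW}.

Let $f_s=\sum s_\nu x^\nu$ be the general element of $\Jac(W)$. For $a\in\Jac(W)$ there is a unique element
\[
\mathcal S_s(a)\in a+z^{-1}\Jac(W)[z^{-1}][[s]]
\]
of the form $[e^{f_s/z}p]$ with $p\in\C[x][[z]][[s]]$. The coefficient $t(s)$ of $z^{-1}$ in $\mathcal S_s(1)$ is a flat coordinate for a Frobenius manifold with pairing $\eta$, and $\mathcal S$ is its fundamental solution \eqref{fund}. The potential of this Frobenius manifold converges near the origin.

\begin{thm}\label{saito}
The Frobenius manifold of $F(W,R)$ is Saito's Frobenius manifold. For general $G$ and $t\in H_0$, the product $\circ_t$ of $F(W,G)$ preserves $H_0$ and agrees there with Saito's product.
\end{thm}

\begin{proof}
Consider a correlator $\langle x^\nu,x^{\nu'},x_{i_1},\dots,x_{i_m}\rangle_0$ of $F(W,R)$ with $m\ge2$, in which $x_i$ occurs $m_i$ times. By the unit axiom, the $i$-th factor of \eqref{prod} has degree at most $\max(m_i-1,0)$. The total degree must be $m-1$, so only one $m_i$ is nonzero. The proof of Theorem \ref{spin} then gives, for $t=\sum t_ix_i$,
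\begin{equation}\label{slice}
x_i\circ_tx^\nu=\begin{cases}x_ix^\nu&(\nu_i<r_i-2),\\ (t_i/r_i)\,x^\nu/x_i^{r_i-2}&(\nu_i=r_i-2).\end{cases}
\end{equation}

On Saito's side take $f_s=\sum t_ix_i$. By \eqref{red}, a term of order $j\ge1$ in $t_i$ in $[e^{f_s/z}x^\nu]$ carries the factor $z^{-j+\lfloor(\nu_i+j)/r_i\rfloor}$. This exponent is negative. So $\mathcal S_s(x^\nu)=[e^{f_s/z}x^\nu]$ and $t(s)=\sum t_ix_i$.

The operator $z\partial_{t_i}$ inserts a factor $x_i$. Moreover $[e^{f_s/z}(r_ix_i^{r_i-1}-t_i)p]=0$ whenever $p$ does not involve $x_i$. Hence Saito's product also satisfies \eqref{slice}, and Lemma \ref{recon} proves the first statement.

The algebra $F(W,G)$ is graded by $\Lambda/\Lambda_0$, with the currents in degree $0$ and $\ep$ in degree $(-2\varrho,0)$. So a correlator vanishes unless
\begin{equation}\label{sel}
\textstyle\sum\nu\equiv-2\varrho\quad\text{and}\quad\sum g\equiv0\pmod R .
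\end{equation}
Thus for $t\in H_0$ the product $\circ_t$ preserves $H_0$, both in $F(W,G)$ and in $F(W,R)$. The two products agree by Proposition \ref{gepner}(2).
\end{proof}

Assume now that $\varrho\in G$. Then every monomial $x^\nu\in H_0$ has integral degree $\deg\nu=\nu\cdot\varrho$. Let $f_s=\sum s_\nu x^\nu$ run over $H_0\cap H^{1,1}$. The rules \eqref{red} are homogeneous for $\deg z=1$, so
\[
I(s,z):=[e^{f_s/z}]=\sum_\nu z^{-\deg\nu}I_\nu(s)\,x^\nu=I_0(s)\cdot1+O(z^{-1}).
\]
Hence $\mathcal S_s(1)=I/I_0$, and we obtain:

\begin{cor}\label{Ifun}
The $J$-function of $F(W,G)$ on $H_0\cap H^{1,1}$ is given by
\[
\cJ(t(s),z)=\frac{I(s,z)}{I_0(s)},\qquad t(s)=\sum_{\deg\nu=1}\frac{I_\nu(s)}{I_0(s)}\,x^\nu .
\]
\end{cor}

\section{Relation with complex geometry}

In this section $N\ge5$, $W=x_1^N+\dots+x_N^N$, and $X=\{W=0\}\subset\mathbb P^{N-1}$. Thus $\dim X=d=N-2$. The Gepner model of $X$ is
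\[
F_X=F(W,G),\qquad G=\Z\varrho+R .
\]
It is of CY type. Its mirror algebra is the Greene--Plesser orbifold $F(W,G^T)$, where $G^T=\{\nu\mid\sum\nu_i\in N\Z\}$.

\subsection{Periods and Gromov--Witten invariants}

We recall two theorems from geometry.

Let $\omega_0$ be the contraction of $dx_1\cdots dx_N$ with the Euler vector field. For a homogeneous polynomial $p$ of degree $nN$, put $\res(p)=n!\,\Res\,(p\,\omega_0/W^{n+1})$. By Griffiths \cite{Gr}, this map kills the elements $\partial_ip'-p'\partial_iW$. It induces an isomorphism from $\Jac(W)^G$ onto $H^d_{\rm prim}(X)$, and the monomials with $\deg\nu=n$ give a basis of the $n$-th graded piece of the Hodge filtration. The hypersurfaces $X_s=\{W=f_s\}$, where $f_s\in\Jac(W)$ has degree $N$, form the universal deformation of $X$.

Let $\mathsf P$ be the hyperplane class. Let $\cJ^{\rm GW}(\tau)\in\C[\mathsf P]/(\mathsf P^{N-1})$ be the small $J$-function of $X$ at $z=1$. Put
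\[
I^{\rm GW}(q)=\sum_{m\ge0}q^{\mathsf P+m}\,\frac{\prod_{j=1}^{Nm}(N\mathsf P+j)}{\prod_{j=1}^m(\mathsf P+j)^N}=I^{\rm GW}_0+I^{\rm GW}_1\mathsf P+\cdots .
\]
The mirror theorem \cite{Gi,LLY} states that $\cJ^{\rm GW}(\tau)=I^{\rm GW}/I_0^{\rm GW}$ for $\tau=I^{\rm GW}_1/I^{\rm GW}_0$. The components of $I^{\rm GW}$ are a basis of solutions of
\begin{equation}\label{PF}
\Bigl(\theta^{N-1}-Nq\prod_{j=1}^{N-1}(N\theta+j)\Bigr)\varphi=0,\qquad\theta=q\frac{d}{dq}.
\end{equation}

\subsection{The two twists of the Gepner model}

Put $\xi=x_1\cdots x_N$. Writing $(s)_j=s(s+1)\cdots(s+j-1)$, define
\[
\varpi_a(\psi)=\sum_{j\ge0}\frac{\bigl(\frac{a+1}N\bigr)_j^{\,N}}{(a+Nj)!}\,\psi^{a+Nj}\qquad(0\le a\le d).
\]

\begin{thm}\label{geom}
The $A$-Hodge numbers of $F_X$ are the Hodge numbers of $X$. The two Frobenius manifolds of $F_X$ are as follows.
\begin{enumerate}
\item The untwisted sectors of the $B$- and $A$-twists are $\Jac(W)^G$ and $\bigoplus_{a=0}^d\C\xi^a$. In both cases the potential is the restriction of Saito's potential to this sector, plus $\frac12t_0\,\eta(t',t')$. Here $t_0$ is the coordinate of the unit, and $t'$ is the component in the twisted sectors. In particular both potentials converge.
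\item On $H^{1,1}(F_X,d_B)\cong H^1(X,T_X)$, the $J$-function is the period map:
\[
\res\,\cJ^B(t(s),1)=\frac1{I_0(s)}\Bigl[\Res\frac{\omega_0}{W-f_s}\Bigr].
\]
Here $H^d(X_s)$ is identified with $H^d(X)$ by parallel transport.
\item On $H^{1,1}(F_X,d_A)=\C\xi$ we have
\[
\cJ^A(t\xi,1)=\sum_a\frac{\varpi_a(\psi)}{\varpi_0(\psi)}\,\xi^a,\qquad t=\frac{\varpi_1(\psi)}{\varpi_0(\psi)} .
\]
Put $q=\psi^{-N}$, and choose a path from $\psi=0$ to $\psi=\infty$ avoiding $\psi^N=N^N$. Then there is a linear isomorphism $\mathbb U\colon\bigoplus_a\C\xi^a\to\C[\mathsf P]/(\mathsf P^{N-1})$ such that
\[
\psi\,\varpi_0(\psi)\;\mathbb U\,\cJ^A(t\xi,1)\quad\text{continues analytically to}\quad I_0^{\rm GW}(q)\,\cJ^{\rm GW}(\tau).
\]
\end{enumerate}
\end{thm}

\begin{proof}
We apply Lemma \ref{states}. For $F(W,G)$ the twisted sectors are $g=j\varrho$ with $1\le j\le N-1$. Each contributes one vector, of bidegree $(j-1,d-j+1)$.

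For $F(W,G^T)$, all $\nu_i$ are equal. So either $g=0$, which gives the vectors $\xi^a$, or all $g_i$ are nonzero. In the second case there is one vector of bidegree $(p,d-p)$ for each monomial $x^{g-\varrho}\in\Jac(W)^G$ with $\deg(g-\varrho)=p$. By Griffiths' theorem, the $A$-Hodge numbers are those of $X$.

In both twists, every twisted vector has $p+\bar p=d\ge3$. So $H^{1,1}$ is untwisted, and every basis vector other than the unit has $p+\bar p\ge2$.

Consider a correlator of basis vectors, none of which is the unit. If exactly one input is twisted, it vanishes by \eqref{sel}. By Theorem \ref{main}(2), a nonzero correlator satisfies $\sum_i(p_i+\bar p_i-2)=2(d-3)$. Two twisted inputs already contribute $2(d-2)$, so this case is impossible as well. Together with the unit axiom and Theorem \ref{saito}, this proves (1).

For (2), a period of $X_s$ is the integral of $\omega_0/(W-f_s)$ over a tube around a cycle in $X$. For small $s$ we can expand in powers of $f_s/W$ on this tube. We get
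\[
\Bigl[\Res\frac{\omega_0}{W-f_s}\Bigr]=\sum_{n\ge0}\frac{\res(f_s^n)}{n!}=\res\,I(s,1).
\]
Now apply Corollary \ref{Ifun}.

For (3), apply Corollary \ref{Ifun} to $F(W,G^T)$ with $f_s=\psi\xi$. By \eqref{red},
\[
[\xi^{a+Nj}]=z^{Nj}\bigl(\tfrac{a+1}N\bigr)_j^{\,N}\,\xi^a\qquad(0\le a\le d),
\]
and $[\xi^{N-1+Nj}]=0$. So $I=\sum_az^{-a}\varpi_a\xi^a$, which is the first formula.

Write $\psi\varpi_a=\sum_jc_jq^{-\kappa_j}$ with $\kappa_j=j+(a+1)/N$. Then
\[
\frac{c_{j+1}}{c_j}=\frac{\kappa_j^{N-1}}{N\prod_{i=1}^{N-1}(N\kappa_j+i)},\qquad\prod_{i=1}^{N-1}(i-N\kappa_0)=0 .
\]
These two identities say that $\psi\varpi_a$ solves \eqref{PF}. The $N-1$ functions $\psi\varpi_a$ have distinct leading exponents, so they form a basis of solutions. Let $\mathbb U$ be the connection matrix from this basis to the components of $I^{\rm GW}$. The mirror theorem completes the proof.
\end{proof}

\begin{rem}
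The genus zero Gromov--Witten potential of $X$ has the same shape as in (1). Its invariants with a primitive input and no unit vanish, by monodromy invariance and the same count of degrees. The remaining invariants are determined by the small quantum product, by Lemma \ref{recon}. So (3) accounts for the whole genus zero theory. It has the form of the Landau--Ginzburg/Calabi--Yau correspondence of \cite{CR,CIR}, with the invariants of the Landau--Ginzburg side now given by correlation functions of $F_X$.
\end{rem}

\begin{exa}
For the quintic, $\cJ=\vac+z^{-1}t+z^{-2}\nabla\mathcal F+\cdots$ shows that the $A$-model potential on $\C\xi$ satisfies $\mathcal F'(t)=\varpi_2/\varpi_0$. Thus
\[
\mathcal F(t)=\frac{t^3}{3!}+\frac{8}{625}\,\frac{t^8}{8!}+\cdots .
\]
The number $8/625$ is the absolutely convergent integral over $M_{0,8}$ of an eight-point function of $F_X$. By Theorem \ref{geom}(3), the continuation of this potential to large volume gives the numbers $2875,\ 609250,\dots$ of \cite{CDGP}.
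\end{exa}

\appendix

\section{Convergence of operator product expansion}

We prove Proposition \ref{cof}. First let $F$ be purely even. We use two known results.

\begin{enumerate}
\item[(a)] Correlation functions exist. For each binary tree, the iterated product of vertex operators converges absolutely to $m_n$ when the variable at each non-root vertex is sufficiently small compared with the variable at its parent \cite{Mo3}.
\item[(b)] A matrix element of a product of intertwining operators among $C_1$-cofinite modules converges in the radial domain. It continues to a multivalued holomorphic function on the configuration space, whose branches span a finite-dimensional space \cite[Theorem 1.6]{Hu}, \cite[\S1]{Mo3}.
\end{enumerate}

Fix a tree $\cT$ and a matrix element $f$ of $m_n$. By local $C_1$-cofiniteness, $f$ is a finite sum $\sum_\beta f_\beta(z)g_\beta(\bar z)$ of products of functions as in (b).

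Let $u$ range over a small ball in $U_\cT$, and let $q$ be small. The monodromies around the divisors $q_S=0$ commute and act on a finite-dimensional space. So $f_\beta(z(q,u))$ is a finite sum of terms $q^\lambda(\log q)^e$ times Laurent series in $q$ with holomorphic coefficients, in multi-index notation. The same holds for $g_\beta$. Hence there is a normally convergent expansion
\begin{equation}\label{nil}
f=\sum c_{\lambda,\mu,e,e'}(u)\,q^\lambda\bar q^\mu(\log q)^e(\log\bar q)^{e'} .
\end{equation}
Its coefficients are real analytic, the powers of the logarithms are bounded, and the exponents lie in finitely many classes modulo $\Z$.

For fixed $u$ such an expansion is unique. Indeed, it extends holomorphically to independent variables $\log q$ and $\log\bar q$, and its coefficients are recovered from the monodromy and from Laurent expansion. The coefficients of \eqref{nil} are therefore real analytic functions on the connected manifold $U_\cT$. So are the coefficients of the $\cT$-series.

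It remains to show that the two sets of coefficients agree on an open set. Take $u$ with $|u^S_1|\gg|u^S_2|\gg\cdots$ at every vertex. Writing each $m(\dots;\lambda_Su^S)$ as a radially ordered product refines $\cT$ to a binary tree. By (a), its series converges absolutely to $f$ for small $q$. Summing first over the new edges, we see that the $\cT$-series converges to $f$. Its exponents lie in finitely many classes modulo $\Z$, because only finitely many summands $M_i\otimes\overline{M_i'}$ occur. By uniqueness it coincides with \eqref{nil}.

For a superalgebra $F$, apply this to the even part of $F\otimes V_\Z$, which is locally $C_1$-cofinite. Replace each odd input $a_i$ by $a_i\otimes\psi^+$ and each even input by $a_i\otimes\vac$. In the fermionic factor, take the matrix element with the lowest vector of the resulting charge. This multiplies both the radial series and the $\cT$-series of $F$ by
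\[
\Delta=\pm\prod_{i<j,\ a_i,a_j\text{ odd}}(z_i-z_j).
\]
The function $\Delta$ has no zeros on $X_n$. In the coordinates $(q,u)$ it is a monomial in $q$ times a polynomial that does not vanish at $q=0$. Dividing by $\Delta$ gives graded symmetric correlation functions for $F$, together with the required expansions. \qed

\section{Unitarity of the WZW model}

We prove Proposition \ref{wzw}. The four-point function below is the classical one of \cite{ZF}.

Let $w$ be the Weyl element of $SU(2)$, acting simultaneously on both sides of $\mathcal W_r$. It is an automorphism with $w^2=1$. Choose a highest weight vector $v_1\in\mathsf L_1\otimes\overline{\mathsf L}_1$ such that $v_1^-=wv_1$ satisfies $(v_1^-,v_1)=1$.

Define $v_{l+1}$ to be the component of $Y(v_1,1)v_l$ in the top level of $\mathsf L_{l+1}\otimes\overline{\mathsf L}_{l+1}$. It is a multiple of the highest weight vector. If $v_l\ne0$, let $\kappa_l$ be the coefficient of $v_l$ in $Y(v_1^-,1)v_{l+1}$. We claim that
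\begin{equation}\label{kappa}
\kappa_l=\frac{\gamma(\frac1r)\,\gamma(\frac{l+2}r)}{\gamma(\frac2r)\,\gamma(\frac{l+1}r)}>0\qquad(0\le l<k).
\end{equation}
In particular all $v_l$ are nonzero, by induction.

The case $l=0$ is our normalization. For $l\ge1$, let $p(z)$ be the coefficient of $v_l$ in $m_3(v_1^-,v_1,v_l;1,z,0)$. Let $\tilde p$ be the same coefficient with the left-moving spin states of the first two inputs exchanged. The Knizhnik--Zamolodchikov equations are
\[
r\,\partial_zp=\frac{l}{2z}\,p+\frac{\tilde p-p/2}{z-1},\qquad
r\,\partial_z\tilde p=-\frac{p+(l/2+1)\tilde p}{z}+\frac{p-\tilde p/2}{z-1},
\]
and similarly in $\bar z$. Thus $|z|^{-l/r}|1-z|^{3/r}p$ solves, in both $z$ and $\bar z$, the hypergeometric equation with parameters
\[
(A,B,C)=\bigl(\tfrac lr,-\tfrac1r,\tfrac{l+1}r\bigr).
\]
Let $u_0,u_1$ be the solutions that are regular and equal to $1$ at $z=0$ and $z=1$, respectively. Let $\tilde u_0,\tilde u_1$ be the other Frobenius solutions. Neither $C$ nor $C-A-B$ is an integer, and $p$ is single-valued. So the expansions in the two channels give
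\[
\kappa_l|u_0|^2+\kappa'|\tilde u_0|^2=|u_1|^2+\kappa''|\tilde u_1|^2 .
\]
The coefficient $1$ on the right is $(v_1^-,v_1)$. By Gauss' connection formulas,
\begin{align*}
u_0&=\frac{\Gamma(C)\Gamma(C-A-B)}{\Gamma(C-A)\Gamma(C-B)}\,u_1+(\cdots)\,\tilde u_1,\\
u_1&=\frac{\Gamma(1-C)\Gamma(1+A+B-C)}{\Gamma(1+A-C)\Gamma(1+B-C)}\,u_0+(\cdots)\,\tilde u_0 .
\end{align*}
Comparing the coefficients of $u_0\bar u_1$ gives
\[
\kappa_l=\frac{\gamma(C-A)\,\gamma(C-B)}{\gamma(C)\,\gamma(C-A-B)},
\]
which is \eqref{kappa}.

Let $\sigma$ be the conjugation of $\mathcal W_r$ that fixes all $v_l$ and commutes with the modes of $\mathsf e,\mathsf h,\mathsf f$ on both sides. Vertex operators of $\mathsf L_1\otimes\overline{\mathsf L}_1$ change $l$ by $\pm1$. Each such component is determined by one matrix element, through Ward identities with real coefficients. These matrix elements are $1$ and $\kappa_l$, which are real. Hence the identity
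\[
\sigma\bigl(a(s,s')a'\bigr)=(\sigma a)(s,s')\,\sigma a'\qquad\text{for all }a',s,s'
\]
holds when $a$ is a current or lies in $\mathsf L_1\otimes\overline{\mathsf L}_1$.

The set of $a$ with this property is closed under all products. Indeed, $Y(Y(a_1,z_1-z_2)a_2,z_2)$ is obtained from $Y(a_1,z_1)Y(a_2,z_2)$ by analytic continuation, and conjugating the coefficients replaces a four-point function $f(z_1,z_2)$ by $\overline{f(\bar z_1,\bar z_2)}$. The currents and $v_1$ generate $\mathcal W_r$, so $\sigma$ is an anti-linear automorphism.

Put $\phi=\sigma w$. This is an anti-linear involution with $\phi(\mathsf e)=-\mathsf f$, $\phi(\mathsf h)=-\mathsf h$ and $\phi(v_1)=v_1^-$. For the Hermitian form $(\phi(-),-)$, invariance gives $\mathsf e_n^\dagger=\mathsf f_{-n}$ and $\mathsf h_n^\dagger=\mathsf h_{-n}$. So the summands of $\mathcal W_r$ are orthogonal, and on each of them the form is a real multiple of the standard positive form. Invariance also gives
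\[
\langle v_{l+1},v_{l+1}\rangle=\langle Y(v_1^-,1)v_{l+1},v_l\rangle=\kappa_l\langle v_l,v_l\rangle .
\]
By \eqref{kappa} all these multiples are positive. Finally, multiplying $v_l$ by $(\gamma(2/r)/\gamma(1/r))^{l/2}$ gives \eqref{norm}. \qed

\end{document}
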